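\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FPdim}{{\rm FPdim}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\Vect}{{\rm Vec}}
\newcommand{\sVect}{{\rm sVec}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\rr}{\mathfrak{r}}

\begin{document}

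\title[Blocks of braided tensor categories]
{Blocks of braided tensor categories and fusion categories of dimension $p^aq^br$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every complex fusion category of Frobenius-Perron dimension $p^aq^br$,
where $p,q,r$ are primes, is weakly group-theoretical. In particular, the simple
non-pointed fusion categories of these dimensions are the representation categories of
eight finite simple groups. The proof rests on a block theory for braided tensor categories.
We show that multiplication by an $r$-integral idempotent of the Grothendieck ring
preserves the $r$-part of the twist, and that in a modular category this property
characterizes such idempotents. This extends the theorems of Brauer-Nesbitt and Osima
from finite groups to all modular categories. The main tool is a divisibility theorem for
representations of braid groups, which we prove using Chern classes.
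\end{abstract}

\maketitle

\section{Introduction}

Exact sequences of tensor categories, introduced by A. Brugui\`eres and S. Natale
(\cite{BN}) and generalized by P. Etingof and S. Gelaki (\cite{EG2}), describe how a tensor
category is assembled from smaller ones. The basic example is the sequence
\begin{equation}\label{equi}
\Rep(G)\to \C^G\to \C
\end{equation}
attached to an action of a finite group $G$ on $\C$. Its dual, in the sense of
\cite[Section 4]{EG2}, has a $G$-graded category as its middle term.

As in group theory, one then wants to know what the building blocks are (see \cite{Na2}).
For fusion categories of integer Frobenius-Perron dimension, and in particular for semisimple
Hopf algebras, all known building blocks come from finite groups. Namely, a fusion category
is {\it weakly group-theoretical} if it can be obtained from $\Vect$ by equivariantizations
\eqref{equi}, group graded extensions, and passing to dual categories. P. Etingof,
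D. Nikshych and V. Ostrik asked whether there is a fusion category of integer dimension which
is not weakly group-theoretical (\cite[Question 2]{ENO}). They showed that there is none in
dimensions $p^aq^b$, $pqr$ and $60$, the case $pq$ having been settled in \cite{EGO}. The
same is known for dimensions below $120$ (\cite{D}), and for nondegenerate braided categories
of dimension $p^aq^bd$ with $d$ square-free (\cite{Na1}).

The goal of this paper is to prove that {\it every fusion category of Frobenius-Perron
dimension $p^aq^br$ is weakly group-theoretical}, for all primes $p,q,r$ and all $a,b\ge 0$
(Theorem \ref{main}). Unlike categories of dimension $p^aq^b$, these need not be solvable.
In fact, the order of every finite simple group with three prime divisors has this form.

The theorem on dimension $p^aq^b$ in \cite{ENO} is proved by running Burnside's argument with
the $S$-matrix of the Drinfeld center in place of the character table. For groups of order
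$p^aq^br$ one also needs block theory (see \cite{Br}), which relates the arithmetic of the
character table to the orders of group elements. We show that block theory exists for modular
categories, the order of the twist $\theta_X$ taking the place of the order of an element.
Say that two simple objects $Y,Y'$ of a modular category $\C$ lie in the same
{\it $r$-block} if the characters $X\mapsto s_{XY}/d_Y$ and $X\mapsto s_{XY'}/d_{Y'}$ of the
Grothendieck ring are congruent modulo a fixed prime $\rr$ above $r$. We prove the following.

(i) A set $B$ of simple objects is a union of $r$-blocks if and only if
$\sum_{Y\in B}s_{XY}s_{W^*Y}=0$ whenever the order of $\theta_X/\theta_W$ is divisible by $r$
(Theorem \ref{osima}).

(ii) The number $\dim(\C)/d_Y^2$ is prime to $\rr$ if and only if $s_{XY}=0$ whenever the
order of $\theta_X$ is divisible by $r$ (Corollary \ref{bn}).

(iii) The twists of two objects in the same $r$-block differ by a root of unity of $r$-power
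order (Theorem \ref{frob}).

These are the analogs of the block orthogonality relations together with Osima's converse, of
the Brauer-Nesbitt theorem on characters of defect zero (see \cite[Chapter 3]{Nav}), and, in
the form of Corollary \ref{frob2}, of the Frobenius theorem on the equation $x^m=1$.
The ``only if'' parts of (i) and (ii) come from a statement about all braided finite tensor
categories with a twist, semisimple or not (Theorem \ref{idem}).

That statement follows from a property of braid groups. Roughly speaking, if the full twist
acts on a representation of a braid group by a root of unity of order $m$, and the number of
moving strands is sufficiently divisible, then the dimension of the representation is
divisible by any prescribed power $m^k$ (Theorem \ref{braid}). For $k=1$ this is a determinant
computation of the kind used by C. Vafa (\cite{V}). For larger $k$ we replace the determinant
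by the $k$-th component of the Chern character.

Several ideas in the proofs have precedents. Chern characters of bundles of conformal blocks
are computed in \cite{MOPPZ}, and W. Chen obtained congruences for mapping class group orbits
from degrees of line bundles (\cite{Ch}). M. Leitz proved the classical Brauer-Nesbitt theorem
by showing that a character value is divisible by all powers of a prime (\cite{L}). Our proof
of the ``if'' part of (i) adapts the proof of the Cauchy theorem by Frobenius-Schur indicators
(\cite{KSZ,BNRW}); that theorem is the case $Y=\mathbf 1$ of (ii). Other recent results on
primes dividing dimensions in braided fusion categories can be found in \cite{Bu}.

The paper is organized as follows. In Section 2 we collect the known results that we use.
In Section 3 we prove the divisibility theorem and develop the theory of blocks. In Section 4
we apply it to fusion categories of dimension $p^aq^br$.

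\begin{remark}
We do not answer the question of \cite{ENO} in general. The smallest integer not covered by
Theorem \ref{main} is $210$, and the smallest one with only three prime divisors is $900$.
\end{remark}

\section{Preliminaries}

\subsection{Twists}\label{twists}
We work over $\mathbb C$, and refer to \cite{EGNO} for the theory of tensor categories.
For a finite tensor category $\C$, let $\Irr(\C)$ be the set of isomorphism classes of simple
objects. It is a basis of the Grothendieck ring $\Gr(\C)$, and all matrices will be written in
this basis. We write $[x:W]$ for the coefficient of $W$ in $x$, and $N_x$ for the operator of
multiplication by $x$.

Let $\C$ be braided, with braiding $c$. By a {\it twist} on $\C$ we mean an automorphism
$\theta$ of the identity functor such that
$$
\theta_{X\otimes Y}=c_{Y,X}c_{X,Y}(\theta_X\otimes\theta_Y),
$$
and such that $\theta_X$ is a root of unity for every simple $X$. The last condition is
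automatic for ribbon fusion categories (\cite{V}, \cite[8.18]{EGNO}). By induction, the braid
which turns $j$ strands through $360$ degrees (the {\it full twist}) acts on
$X_1\otimes\cdots\otimes X_j$ by
\begin{equation}\label{fulltwist}
\theta_{X_1\otimes\cdots\otimes X_j}\circ(\theta_{X_1}\otimes\cdots\otimes\theta_{X_j})^{-1}.
\end{equation}

Fix a prime $r$ and a maximal ideal $\rr$ above $r$ in the ring of all algebraic integers.
Let $\OO$ be the localization of this ring at $\rr$. It is a valuation ring with fraction field
$\overline{\mathbb Q}$, hence Henselian, and $\bigcap_k r^k\OO=0$.
A root of unity factors uniquely as $\zeta=\zeta_r\zeta_{r'}$, where the order of $\zeta_r$ is a
power of $r$ and the order of $\zeta_{r'}$ is prime to $r$. We call a simple object $X$
{\it $r$-singular} if $(\theta_X)_r\ne 1$. Let $T$, $T_r$, $T_{r'}$ be the diagonal matrices
with entries $\theta_X$, $(\theta_X)_r$, $(\theta_X)_{r'}$.

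\subsection{Modular categories}\label{modular}
Let $\C$ be a (semisimple) modular category, $d_X$ the dimension of $X$, and
$s_{XY}=\Tr(c_{Y,X}c_{X,Y})$. We recall some formulas from \cite[8.13--8.15]{EGNO}. We have
$s_{X^*Y}=\overline{s_{XY}}$ and
\begin{equation}\label{bal}
s_{XY}=\theta_X^{-1}\theta_Y^{-1}\sum_W[X\otimes Y:W]\,\theta_Wd_W.
\end{equation}
The characters of $\Gr(\C)$ are the maps $\chi_Y(X)=s_{XY}/d_Y$, $Y\in\Irr(\C)$, and their values
are algebraic integers. The primitive idempotent of $\Gr(\C)\otimes\overline{\mathbb Q}$ attached
to $\chi_Y$ is
\begin{equation}\label{eY}
e_Y=\frac{d_Y^2}{\dim(\C)}\sum_X\chi_Y(X^*)X.
\end{equation}
In particular, $\dim(\C)/d_Y^2=\sum_X\chi_Y(X)\chi_Y(X^*)$ is an algebraic integer.
The Gauss sum $\tau=\sum_Yd_Y^2\theta_Y$ satisfies
\begin{equation}\label{gauss}
\tau\overline\tau=\dim(\C),\qquad \sum_Yd_Y\theta_Y\chi_X(Y)=\theta_X^{-1}\tau.
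\end{equation}

Let $S=(s_{XY})/\sqrt{\dim(\C)}$. Then $SN_xS^{-1}$ is the diagonal matrix with entries
$\chi_Y(x)$. For $m\ge 1$ put
$$
\Psi_m(x):=ST^mN_xT^{-m}S^{-1}.
$$
We will use three known theorems.

(a) (Galois symmetry, \cite{CG}.) For every
$\sigma\in{\rm Gal}(\overline{\mathbb Q}/\mathbb Q)$ there is a signed permutation matrix
$G_\sigma$ with $\sigma(S)=G_\sigma S$.

(b) (The generalized Bantay formula, \cite{NS}; see also \cite{BJT}.) For simple $X,Y,W$, the entry
of $\Psi_m(X)$ in row $W$ and column $Y$ is the trace of an operator on
$\Hom(Y,W\otimes X^{\otimes m})$ whose $m$-th power is the scalar $\theta_Y/\theta_W$.
(This entry is the generalized Frobenius-Schur indicator $\nu_{m,1}(X)$ attached to the object
$W^*\boxtimes Y$ of $\Z(\C)=\C\boxtimes\C^{\rm rev}$.)

(c) (The congruence property, \cite{NS}, \cite[Theorem II]{DLN}.) There are an integer $n$,
divisible by the order of $T$, a root of unity $\xi$, and a representation $\rho$ of
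$SL_2(\mathbb Z/n)$ such that
$$
\rho\begin{pmatrix}1&1\\0&1\end{pmatrix}=\xi T,\qquad
\rho\begin{pmatrix}1&0\\-1&1\end{pmatrix}=\xi STS^{-1}=\xi S^{-1}TS.
$$

\subsection{Weakly group-theoretical categories}\label{wgt}
A fusion category is {\it nilpotent} if it is obtained from $\Vect$ by a sequence of group graded
extensions, and {\it weakly group-theoretical} if it is Morita equivalent to a nilpotent one.
It is {\it solvable} if moreover the groups can be taken to be cyclic. The class of weakly
group-theoretical categories is closed under graded extensions, equivariantizations, Morita
equivalence, Deligne products and passing to fusion subcategories
(\cite[Proposition 4.1]{ENO}).

A fusion category is {\it integral} if all its objects have integer Frobenius-Perron dimensions.
We always give such a category the spherical structure for which $d_X=\FPdim(X)$
(\cite[9.5, 9.6]{EGNO}). An integral nondegenerate braided fusion category $\B$ is then modular,
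and $d_X^2$ divides $\dim(\B)$ for every simple $X$ (\cite{EG1}). By \eqref{bal},
$s_{XY}/d_Xd_Y$ is a weighted average, with positive rational weights, of the eigenvalues of
$c_{Y,X}c_{X,Y}$. Thus $|\chi_X(Y)|\le d_Y$, and $\chi_X(Y)=d_Y$ exactly when $X$ and $Y$
centralize each other.

We will also use the following facts about such a category $\B$ (see \cite{DGNO}).
The centralizer $\D'$ of a fusion subcategory $\D$ satisfies $\D''=\D$, and if $\D$ is
nondegenerate then $\B=\D\boxtimes\D'$. If $\B$ contains a Tannakian subcategory $\Rep(G)$, then
$\B$ is the $G$-equivariantization of a $G$-graded extension of an integral modular category of
dimension $\dim(\B)/|G|^2$. Finally, a symmetric fusion category with no nontrivial Tannakian
subcategory is $\Vect$ or the category $\sVect$ of super vector spaces.

\subsection{Chern classes of flat bundles}\label{chern}
Let $P$ be a smooth complex projective variety, and $D$ a simple normal crossing divisor in $P$
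such that all nonempty intersections of components of $D$ are connected. Consider a local system
on $P\setminus D$ whose monodromy around each component has only $M$-th roots of unity as
eigenvalues. Let $E$ be its Deligne extension (\cite{De}). This is the unique vector bundle with a
flat logarithmic connection on $P$ which extends the local system, and whose residue
$R_{D'}\in\End(E|_{D'})$ along each component $D'$ has eigenvalues in $[0,1)$.

The eigenvalues of $\exp(-2\pi i R_{D'})$ are those of the monodromy around $D'$, so the
eigenvalues of $R_{D'}$ lie in $\frac1M\mathbb Z$. The residues commute along intersections of
components. Hence, if $D_1,\dots,D_k$ are components with nonempty intersection (repetitions are
allowed), then $\Tr(R_{D_1}\cdots R_{D_k})$ is a constant belonging to $M^{-k}\mathbb Z$.
By \cite[Appendix B, Corollary B.3]{EV},
\begin{equation}\label{EV}
k!\,{\rm ch}_k(E)=(-1)^k\sum_{(D_1,\dots,D_k)}\Tr(R_{D_1}\cdots R_{D_k})\,[D_1]\cdots[D_k],
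\end{equation}
where the sum is over all such ordered $k$-tuples. The left side is a polynomial with integer
coefficients in the Chern classes of $E$, so it is an integral class.

\section{Blocks}

\subsection{A divisibility theorem for braid group representations}
Let $B_{n+1}$ be the braid group on strands $0,1,\dots,n$, and let $B_{1,n}$ be the subgroup of
braids whose permutation fixes $0$. By a {\it partial twist} we mean a conjugate in $B_{n+1}$ of
the full twist on $j$ adjacent strands, $2\le j\le n+1$. Partial twists are pure braids, so they
belong to $B_{1,n}$.

\begin{theorem}\label{braid}
Let $M,k\ge 1$, and let $n$ be a positive multiple of $(2k)!\,M^k$. Let $V$ be a finite
dimensional complex representation of $B_{1,n}$ on which all eigenvalues of all partial twists are
$M$-th roots of unity. Suppose that the full twist on all $n+1$ strands has a single eigenvalue on
$V$, of order $m$. Then $m^k$ divides $\dim(V)$.
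\end{theorem}

\begin{proof}
Let $U\subset\mathbb C^{n+1}$ be the set of points $(z_0,\dots,z_n)$ with distinct coordinates.
The symmetric group $\mathfrak S_n$ permutes $z_1,\dots,z_n$, and
$\pi_1(U/\mathfrak S_n)=B_{1,n}$. So $V$ defines an $\mathfrak S_n$-equivariant local system on $U$.

Embed $\mathbb C^{n+1}$ in $\mathbb P^{n+1}$, with hyperplane at infinity $H$. For each partition
$\pi$ of $\{0,\dots,n\}$, other than the partition into singletons, let
$L_\pi\subset\mathbb P^{n+1}$ be the closure of the subspace on which $z_i=z_j$ whenever $i,j$ lie
in the same part. Its codimension is $c(\pi)=\sum_{I\in\pi}(|I|-1)$, and it is transversal to $H$.
Let $P$ be obtained from $\mathbb P^{n+1}$ by blowing up the (strict transforms of the) $L_\pi$ in
order of increasing dimension. The group $\mathfrak S_n$ acts on $P$. By \cite{DP}, the divisor
$P\setminus U$ is as in Subsection \ref{chern}. Its components are the divisors $D_\pi$ lying
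over $L_\pi$, and the pullback $D_\infty$ of $H$.

Along a small loop around $D_\pi$, the points $z_i$ form small clusters indexed by the parts of
$\pi$, and each cluster makes a full turn. So the monodromy around $D_\pi$ is a product of commuting
partial twists. The monodromy around $D_\infty$ is the inverse of the full twist. Therefore
\eqref{EV} applies to the Deligne extension $E$. Multiplying it by $[D_\infty]^{n+1-k}$ and
integrating over $P$, we find that
\begin{equation}\label{sum}
\sum_{(D_1,\dots,D_k)}\Tr(R_{D_1}\cdots R_{D_k})\int_P[D_1]\cdots[D_k][D_\infty]^{n+1-k}\in\mathbb Z.
\end{equation}
Every term lies in $M^{-k}\mathbb Z$. The bundle $E$ with its connection is
$\mathfrak S_n$-equivariant by uniqueness, so the terms are constant on $\mathfrak S_n$-orbits of
tuples.

Consider a tuple, other than $(D_\infty,\dots,D_\infty)$, which gives a nonzero term. Let $D_\pi$ be
its first entry different from $D_\infty$. Then $c(\pi)\le k$, since otherwise the intersection of
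$n+1-k$ generic hyperplanes would miss $L_\pi$. Let $J$ be the set of $i\in\{1,\dots,n\}$ which
belong to a part of $\pi$ with at least two elements, and let $j=|J|$. Then
$1\le j\le 2c(\pi)\le 2k$. The stabilizer of the tuple preserves $J$, so the size of its orbit is
divisible by
$$
\binom nj=\frac nj\binom{n-1}{j-1}.
$$
This number is divisible by $M^k$, because $j$ divides $(2k)!$. Hence the orbit contributes an
integer to \eqref{sum}.

It follows that the remaining term $\Tr(R_{D_\infty}^k)$ is an integer. The residue $R_{D_\infty}$
has a single eigenvalue $h$, which is a rational number with denominator exactly $m$. Thus
$h^k\dim(V)\in\mathbb Z$, and the theorem follows.
\end{proof}

\subsection{Idempotents and twists}
Let $\C$ be a braided finite tensor category with a twist $\theta$, and let $M$ be the order of $T$.

\begin{theorem}\label{idem}
Let $Y,W$ be simple objects of $\C$ such that the order of $\theta_W/\theta_Y$ is divisible by $r$.

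(i) If $k\ge1$ and $n$ is a positive multiple of $(2k)!\,M^{k+1}$, then $[Yx^n:W]\in r^k\OO$ for all
$x\in\Gr(\C)\otimes\OO$.

(ii) If $e\in\Gr(\C)\otimes\OO$ is an idempotent, then $[Ye:W]=0$. In other words, $N_e$ commutes
with $T_r$.
\end{theorem}

\begin{proof}
(i) Let $X_1,\dots,X_l$ be the simple objects. For a tuple $\mathbf n=(n_1,\dots,n_l)$ of nonnegative
integers with sum $n$, let
$$
V_{\mathbf n}:=\bigoplus\Hom(P(W),Y\otimes X_{i_1}\otimes\cdots\otimes X_{i_n}),
$$
where $P(W)$ is the projective cover of $W$, and the sum is over the sequences $(i_1,\dots,i_n)$ in
which each $i$ occurs $n_i$ times. If $x=\sum_ia_iX_i$, then
$$
[Yx^n:W]=\sum_{\mathbf n}a_1^{n_1}\cdots a_l^{n_l}\dim(V_{\mathbf n}).
$$
So it is enough to show that $r^k$ divides each $\dim(V_{\mathbf n})$. Let $r^t$ be the largest power
of $r$ dividing $M$. By our assumption on $Y$ and $W$, we have $t\ge 1$.

Suppose first that some $n_i$ is not divisible by $r^t$. The summands of $V_{\mathbf n}$ are isomorphic
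to each other, and their number is a multiple of $\binom n{n_i}=\frac n{n_i}\binom{n-1}{n_i-1}$. Since
$r^{t(k+1)}$ divides $n$, this is divisible by $r^k$.

Now suppose that all $n_i$ are divisible by $r^t$. The braiding defines an action of $B_{1,n}$ on
$V_{\mathbf n}$. The endomorphism $\theta_X^M-1$ is nilpotent for every object $X$, so by
\eqref{fulltwist} all eigenvalues of partial twists are $M$-th roots of unity. By \eqref{fulltwist} and
the naturality of $\theta$, the full twist acts by
$$
f\mapsto\theta_Y^{-1}\prod_i\theta_{X_i}^{-n_i}\cdot f\circ\theta_{P(W)}.
$$
Since $\End(P(W))$ is a local algebra, $\theta_{P(W)}-\theta_W$ is nilpotent. So the full twist has the
single eigenvalue $\theta_W\theta_Y^{-1}\prod_i\theta_{X_i}^{-n_i}$. The order of each
$\theta_{X_i}^{n_i}$ is prime to $r$, hence the order of this eigenvalue is divisible by $r$. By Theorem
\ref{braid}, $r^k$ divides $\dim(V_{\mathbf n})$.

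(ii) Since $e^n=e$ for all $n\ge1$, part (i) shows that $[Ye:W]\in r^k\OO$ for all $k$.
\end{proof}

\begin{example}
Let $\C$ be the Fibonacci category, with simple objects $\mathbf 1,X$ and $X^2=\mathbf 1+X$. Then
$\theta_X$ has order $5$, and $[X^n:X]$ is the Fibonacci number $F_n$. Here Theorem \ref{idem}(i) is a
weak form of the fact that $5^k$ divides $F_n$ whenever $5^k$ divides $n$.
\end{example}

\subsection{Characterization of blocks in terms of twists}
For the rest of this section $\C$ is a modular category.

\begin{definition}
Two simple objects $Y,Y'$ are in the same {\it $r$-block} if $\chi_Y(X)\equiv\chi_{Y'}(X)$ modulo
$\rr$ for all $X$.
\end{definition}

\begin{theorem}\label{osima}
Let $B\subseteq\Irr(\C)$, and $e_B:=\sum_{Y\in B}e_Y$. The following are equivalent:

(i) $B$ is a union of $r$-blocks.

(ii) $e_B\in\Gr(\C)\otimes\OO$.

(iii) $\sum_{Y\in B}s_{XY}s_{W^*Y}=0$ for all simple $X,W$ with $(\theta_X)_r\ne(\theta_W)_r$.
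\end{theorem}

\begin{proof}
The maximal ideals of $\Gr(\C)\otimes\OO$ are the kernels of the reductions of the characters $\chi_Y$
modulo $\rr$. Since $\OO$ is Henselian, this algebra is the product of its localizations at these ideals.
So (i) and (ii) are equivalent.

By \eqref{eY}, the sum in (iii) equals $\dim(\C)[Xe_B:W]$. Thus (iii) says that $N_{e_B}$ commutes with
$T_r$, and (ii) implies (iii) by Theorem \ref{idem}(ii).

It remains to prove that (iii) implies (ii). Let $A\subseteq\Gr(\C)$ be the subring of elements $x$ such
that $N_x$ commutes with $T_r$. This condition amounts to the vanishing of certain entries of $N_x$. Hence
$\Gr(\C)/A$ is torsion free, and (iii) means that $e_B\in A\otimes\overline{\mathbb Q}$.

We claim that $A/rA$ is reduced. Let $x=\sum_Xa_XX\in A$ be such that $x^r\in rA$. We must show that
$x\in rA$. Since $\Gr(\C)$ is commutative, the element $y:=\sum_Xa_XX^r$ is congruent to $x^r$ modulo $r$,
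so $y\in r\Gr(\C)$. Let $Y,W$ be simple, and let $\eta$ be an $r$-th root of $\theta_Y/\theta_W$. All such
roots are congruent modulo $\rr$, so Subsection \ref{modular}(b) gives
$$
\Psi_r(x)_{W,Y}\equiv\eta\sum_Xa_X[W\otimes X^{\otimes r}:Y]=\eta\,[Wy:Y]\equiv 0\pmod{\rr}.
$$

Choose $u\ge1$, prime to the order of $T$, such that $T_{r'}^u=T_{r'}^r$. Since $N_x$ commutes with $T_r$,
we have $\Psi_r(x)=\Psi_u(x)$. Choose a Galois automorphism $\sigma$ with $\sigma(T)=T^u$. By Subsection
\ref{modular}(a),
$$
\sigma(\Psi_1(x))=G_\sigma\Psi_u(x)G_\sigma^{-1}.
$$
Therefore all entries of $\sigma(\Psi_1(x))$ lie in $\rr$. By Subsection \ref{modular}(b) for $m=1$, the
entry of this matrix in row $\mathbf 1$ and column $Y$ is $\sigma(\theta_Y)a_Y$. So $r$ divides every $a_Y$,
and $x\in A\cap r\Gr(\C)=rA$. This proves the claim.

Thus $A/rA$ is a product of finite fields, and the discriminant of $A$ is prime to $r$. It follows that
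$A\otimes\OO$ contains every element of $A\otimes\overline{\mathbb Q}$ which is integral over $\OO$. In
particular, it contains the idempotent $e_B$.
\end{proof}

\begin{corollary}\label{bn}
(i) Let $Y$ be a simple object. Then $\dim(\C)/d_Y^2\notin\rr$ if and only if $s_{XY}=0$ for all
$r$-singular $X$.

(ii) {\rm (\cite{BNRW})} An $r$-singular object exists if and only if $\dim(\C)\in\rr$.
\end{corollary}

\begin{proof}
(i) By \eqref{eY}, $e_Y$ has coefficients in $\OO$ if and only if $\dim(\C)/d_Y^2\notin\rr$. For
$B=\{Y\}$, condition (iii) of Theorem \ref{osima} with $W=\mathbf 1$ gives $s_{XY}=0$ for all $r$-singular
$X$. Conversely, this vanishing implies condition (iii), since if $(\theta_X)_r\ne(\theta_W)_r$ then $X$ or
$W^*$ is $r$-singular.

(ii) Take $Y=\mathbf 1$ in (i), and recall that $s_{X\mathbf 1}=d_X\ne0$.
\end{proof}

\begin{example}
Let $\C=\Z(\Rep(G))$. Its simple objects are labeled by pairs $(g,\pi)$, where $g\in G$ and $\pi$ is an
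irreducible character of the centralizer of $g$. The twist of $X=(g,\pi)$ is $\pi(g)/\pi(1)$. If $r$ divides
the order of $g$, we can therefore choose $\pi$ so that $X$ is $r$-singular. For $Y=(1,\chi)$, the number
$s_{XY}$ vanishes if and only if $\chi(g)$ does. So Corollary \ref{bn}(i) contains the Brauer-Nesbitt theorem:
if $r$ does not divide $|G|/\chi(1)$, then $\chi$ vanishes on elements of order divisible by $r$.
\end{example}

\subsection{The Frobenius theorem}
This subsection is not needed for Section 4. Let $\rho$ and $n$ be as in Subsection \ref{modular}(c). Write
$n=n_rn_{r'}$, where $n_r$ is the largest power of $r$ dividing $n$, so that
$$
SL_2(\mathbb Z/n)=SL_2(\mathbb Z/n_r)\times SL_2(\mathbb Z/n_{r'}).
$$

\begin{theorem}\label{frob}
(i) The group $\rho(SL_2(\mathbb Z/n_r))$ preserves the span of each $r$-block.

(ii) If $Y,Y'$ are in the same $r$-block then $(\theta_Y)_{r'}=(\theta_{Y'})_{r'}$.

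(iii) The matrices in $\rho(SL_2(\mathbb Z/n_{r'}))$ have entries in $\OO$.
\end{theorem}

\begin{proof}
Up to scalar roots of unity, $\rho(SL_2(\mathbb Z/n_r))$ is generated by $T_r$ and $ST_rS^{-1}$, and
$\rho(SL_2(\mathbb Z/n_{r'}))$ is generated by $T_{r'}$ and $S^{-1}T_{r'}S$.

(i) The projection onto the span of a block $B$ is the diagonal matrix $SN_{e_B}S^{-1}$. It commutes with
$T_r$, and by Theorem \ref{osima} it commutes with $ST_rS^{-1}$.

(ii) Let $z=\sum_Y(\theta_Y)_{r'}e_Y$. Then $N_z=S^{-1}T_{r'}S$, which commutes with $T_r$ because the two
factors of $SL_2(\mathbb Z/n)$ commute. For a root of unity $\zeta$, let $B(\zeta)$ be the set of $Y$ with
$(\theta_Y)_{r'}=\zeta$. The idempotent $e_{B(\zeta)}$ is a polynomial in $z$, so $N_{e_{B(\zeta)}}$ also
commutes with $T_r$. By Theorem \ref{osima}, $B(\zeta)$ is a union of $r$-blocks.

(iii) By the above, $z=\sum_\zeta\zeta\,e_{B(\zeta)}$ lies in $\Gr(\C)\otimes\OO$. So both generators have
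entries in $\OO$.
\end{proof}

\begin{corollary}\label{frob2}
Let $\C$ be an integral modular category, and let $\dim(\C)=N_1N_2$ with $N_1,N_2$ coprime. Then $N_1$ divides
the sum of $d_Y^2$ over the simple objects $Y$ such that the order of $\theta_Y$ is prime to $N_2$.
\end{corollary}

\begin{proof}
Let $B$ be the set of these objects, and let $r$ be a prime divisor of $N_1$. By Theorem \ref{frob}(ii), $B$ is a
union of $r$-blocks. Hence $[e_B:\mathbf 1]=\sum_{Y\in B}d_Y^2/\dim(\C)$ lies in $\OO$.
\end{proof}

\section{Fusion categories of dimension $p^aq^br$}

\subsection{Primitive modular categories}

\begin{definition}
An integral modular category is {\it primitive} if it is not pointed, has no nontrivial Tannakian subcategory,
and has no nontrivial proper nondegenerate fusion subcategory.
\end{definition}

In this subsection $\B$ is a primitive category. Every symmetric subcategory of $\B$ is then $\Vect$ or $\sVect$.

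Let $\B_{\rm pt}$ be the subcategory generated by the invertible objects. If it is nondegenerate, then it is
trivial. Otherwise $\B_{\rm pt}\cap\B_{\rm pt}'=\sVect$, so $\B_{\rm pt}=\sVect\boxtimes\B_0$ with $\B_0$
nondegenerate (\cite[Proposition 2.6(ii)]{ENO}), and $\B_0$ is trivial. Thus $\B$ has at most one nontrivial
invertible object. If there is one, we denote it by $\delta$; it satisfies $\theta_\delta=-1$.

Put $\E:=\B_{\rm pt}'$, so that $\B_{\rm pt}=\E'\subseteq\E$. If $\delta$ does not exist then $\E=\B$. If it
exists, then for a simple object $Y$ the square of the braiding on $\delta\otimes Y$ is the scalar
$\chi_Y(\delta)$. This scalar is $1$ for $Y\in\E$ and $-1$ for $Y\notin\E$, and
\begin{equation}\label{delta}
\theta_{\delta\otimes Y}=-\chi_Y(\delta)\theta_Y.
\end{equation}
In particular, tensoring with $\delta$ has no fixed points on $\Irr(\E)$.

The next two statements are a version of the Burnside argument of \cite[Section 7]{ENO}. We include the proofs,
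since we need to allow powers of $2$ when $\delta$ exists.

\begin{lemma}\label{orth}
Let $\D\subseteq\E$ be a fusion subcategory, $X\in\E$ a simple object which does not centralize $\D$, and $\ell$ a
prime. Then there is a noninvertible simple object $Y\in\D$ such that $\ell\nmid d_Y$ and $s_{XY}\ne0$.
\end{lemma}

\begin{proof}
The element $R=\sum_{Y\in\Irr(\D)}d_YY$ satisfies $WR=d_WR$ for all $W\in\D$. Since $\chi_X(W)\ne d_W$ for some
$W\in\D$, we get $\chi_X(R)=0$, i.e.,
$$
\sum_{Y\in\Irr(\D)}d_Y\chi_X(Y)=0.
$$
The group of invertible objects of $\D$ acts freely on $\Irr(\D)$, and it preserves the summands because $X\in\E$.
Dividing by the order of this group, we obtain
$$
1+\sum_Yd_Y\chi_X(Y)=0,
$$
where $Y$ runs over representatives of the orbits of noninvertible objects. Some term of this sum is not divisible
by $\ell$, which gives the required $Y$.
\end{proof}

\begin{proposition}\label{burn}
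No noninvertible simple object of $\E$ has prime power dimension.
\end{proposition}

\begin{proof}
Suppose that $X\in\E$ is simple and $d_X>1$ is a power of a prime $\ell$. Let $\D$ be the fusion subcategory
generated by $X$. It is not pointed, hence not symmetric, so $X$ does not centralize $\D$. Let $Y$ be given by
Lemma \ref{orth}.

The numbers $s_{XY}/d_X$ and $s_{XY}/d_Y$ are algebraic integers, and $d_X,d_Y$ are coprime. So $s_{XY}/d_Xd_Y$ is a
nonzero algebraic integer. It is an average of roots of unity with rational weights, so all its conjugates have
absolute value at most $1$. Hence they all have absolute value $1$, and
$$
\chi_X(Y\otimes Y^*)=|\chi_X(Y)|^2=d_Y^2.
$$
Therefore $X$ centralizes every simple constituent of $Y\otimes Y^*$. These constituents thus lie in the symmetric
category $\D\cap\D'$, which is $\Vect$ or $\sVect$. An invertible object occurs in $Y\otimes Y^*$ at most once, so
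$d_Y^2\le2$. This is impossible, since $d_Y$ is an integer greater than $1$.
\end{proof}

\begin{lemma}\label{orth2}
Let $X$ be any noninvertible simple object of $\B$, and let $\ell$ be a prime which divides the dimension of some
simple object of $\B$. Then there is a noninvertible simple object $Y\in\E$ such that $\ell\nmid d_Y$ and
$s_{XY}\ne0$.
\end{lemma}

\begin{proof}
Since $X\notin\E'$, the case $X\in\E$ is Lemma \ref{orth} for $\D=\E$. So assume that $X\notin\E$. Then $\delta$
exists and $\chi_X(\delta)=-1$.

Put $F(Y)=d_Y\theta_Y\chi_X(Y)$. By \eqref{delta}, $F(\delta\otimes Y)=\chi_Y(\delta)F(Y)$. So the sum of $F(Y)$ over
the simple objects $Y\notin\E$ is zero, while on $\Irr(\E)$ the function $F$ is invariant under tensoring with
$\delta$. Hence \eqref{gauss} gives
$$
\theta_X^{-1}\tau=2\beta,\qquad\beta=1+\sum_Yd_Y\theta_Y\chi_X(Y),
$$
where $Y$ runs over representatives of the orbits of noninvertible simple objects of $\E$.

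Suppose that the required $Y$ does not exist. Then $\beta\equiv1$ modulo $\ell$, so $\dim(\B)/4=\beta\overline\beta$
is an integer prime to $\ell$. Let $W$ be a simple object with $\ell\mid d_W$. Since $d_W^2$ divides $\dim(\B)$, we
conclude that $\ell=2$ and that $\dim(\B)/d_W^2$ is odd. But $\delta$ is $2$-singular, so $s_{\delta W}=0$ by Corollary
\ref{bn}(i). This contradicts $s_{\delta W}=\pm d_W$.
\end{proof}

\begin{theorem}\label{three}
Let $\B$ be a primitive category, and let $r$ be a prime such that $r^3\nmid\dim(\B)$. Let $\Pi$ be the set of primes,
other than $r$, which divide the dimension of some simple object of $\B$. Then $|\Pi|\ge3$.
\end{theorem}

\begin{proof}
We first find a noninvertible simple object $X$ such that
\begin{equation}\label{van}
s_{XW}=0\ \text{ for every simple $W$ with } r\mid d_W.
\end{equation}
If there is no such $W$, any noninvertible simple object will do. Otherwise $r^2$ divides $\dim(\B)$, and by Corollary
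\ref{bn}(ii) there is an $r$-singular object $X$. For every simple $W$ with $r\mid d_W$, the integer $\dim(\B)/d_W^2$ is
prime to $r$. So \eqref{van} holds by Corollary \ref{bn}(i). The object $X$ is not invertible, since otherwise we would
have $|s_{XW}|=d_W$.

Now suppose that $|\Pi|\le2$. Let $\ell\in\Pi$, or let $\ell=r$ if $\Pi$ is empty. As $\B$ is not pointed, in both cases
$\ell$ divides the dimension of some simple object. Let $Y\in\E$ be given by Lemma \ref{orth2}. Then $d_Y$ is prime to
$\ell$, and by \eqref{van} it is prime to $r$. So $d_Y$ is a prime power, contrary to Proposition \ref{burn}.
\end{proof}

\subsection{The main theorem}
Let $p,q,r$ be distinct primes, and $a,b\ge0$.

\begin{theorem}\label{mainbr}
Every integral modular category of dimension $p^aq^br^cd$, where $0\le c\le2$ and $d$ is a square-free integer prime to
$pqr$, is weakly group-theoretical.
\end{theorem}

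\begin{proof}
Every divisor of such a number has the same form. Let $\B$ be a counterexample of smallest dimension. We use the facts
recalled in Subsection \ref{wgt}. The category $\B$ is not pointed. It has no nontrivial proper nondegenerate subcategory,
since otherwise it would be a Deligne product of two weakly group-theoretical categories. It has no nontrivial Tannakian
subcategory, since otherwise it would be an equivariantization of a graded extension of a weakly group-theoretical
category. So $\B$ is primitive.

Since $d_X^2$ divides $\dim(\B)$ for every simple $X$, only $p,q,r$ can divide $d_X$. This contradicts Theorem \ref{three}.
\end{proof}

\begin{theorem}\label{main}
Every fusion category of Frobenius-Perron dimension $p^aq^br$ is weakly group-theoretical.
\end{theorem}

\begin{proof}
By \cite[Theorem 3.10]{GN}, a fusion category of integer dimension is a graded extension of an integral one. So it suffices
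to consider an integral fusion category $\C$ whose dimension divides $p^aq^br$. Its center $\Z(\C)$ is an integral modular
category of dimension $\FPdim(\C)^2$, so it is weakly group-theoretical by Theorem \ref{mainbr}. Hence so is the Morita
equivalent category $\C\boxtimes\C^{\rm op}$, and therefore so is $\C$.
\end{proof}

\subsection{Consequences}
By \cite{H} and the classification of finite simple groups, the simple groups whose order has exactly three prime divisors are
\begin{equation}\label{list}
\begin{gathered}
A_5,\quad A_6,\quad PSL_2(7),\quad PSL_2(8),\\
PSL_2(17),\quad PSL_3(3),\quad PSU_3(3),\quad PSU_4(2).
\end{gathered}
\end{equation}
Their orders are $60$, $360$, $168$, $504$, $2448$, $5616$, $6048$, $25920$. As in \cite{ENO}, we call a fusion category
{\it simple} if it has no nontrivial proper fusion subcategory.

\begin{corollary}
Let $\C$ be a fusion category of Frobenius-Perron dimension $N=p^aq^br$.

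(i) If $\C$ is simple and not pointed, then $\C\cong\Rep(G)$ for a group $G$ in the list \eqref{list}.

(ii) If $N$ is not divisible by any of $60$, $168$, $2448$, $5616$, then $\C$ is solvable.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $\C$ is Morita equivalent to a category obtained from $\Vect$ by successive graded extensions by groups
$G_1,\dots,G_m$. Refining the gradings, we may assume that these groups are simple. We have $\prod_i|G_i|=N$.

(i) Let $G=G_m$. Then $\Z(\C)$ contains $\Rep(G)$ as a Tannakian subcategory (\cite[Proposition 2.9]{ENO}), so $|G|^2\le N^2$.
If the forgetful functor maps $\Rep(G)$ to $\Vect$, then by the same proposition $\C$ is faithfully $G$-graded. Being simple, it
is then pointed, which is excluded. So the functor $\Rep(G)\to\C$ is surjective. Since $|G|\le N$, it is an equivalence
(\cite[6.3]{EGNO}). The group $G$ is nonabelian because $\C$ is not pointed, so by Burnside's theorem it belongs to \eqref{list}.

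(ii) The order of each group in \eqref{list} is divisible by one of these four numbers. So all $G_i$ are cyclic.
\end{proof}

\begin{corollary}
Every semisimple complex Hopf algebra of dimension $p^aq^br$ is weakly group-theoretical, and admits the structure of a Kac algebra.
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{main} applied to the representation category. The second follows from it by
\cite[Corollary 5.21]{GHR}.
\end{proof}

The hypothesis on the exponent of $r$ is used only to obtain \eqref{van}. When $r^3$ divides $\dim(\B)$, a simple object $W$ with
$r\mid d_W$ need not form a block by itself, and Corollary \ref{bn} does not apply to it.

\begin{question}
Is every fusion category of Frobenius-Perron dimension $p^aq^br^c$ weakly group-theoretical?
\end{question}

\begin{thebibliography}{MOPPZ}

\bibitem[BJT]{BJT} D. Barter, C. Jones and H. Tucker. Eigenvalues of rotations and braids in spherical fusion categories. {\em J. Algebra} {\bf 515} (2018), 52--76.

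\bibitem[Br]{Br} R. Brauer. On simple groups of order $5\cdot3^a\cdot2^b$. {\em Bull. Amer. Math. Soc.} {\bf 74} (1968), 900--903.

\bibitem[BN]{BN} A. Brugui\`eres and S. Natale. Exact sequences of tensor categories. {\em Int. Math. Res. Not.} (2011), no. 24, 5644--5705.

\bibitem[BNRW]{BNRW} P. Bruillard, S.-H. Ng, E. Rowell and Z. Wang. Rank-finiteness for modular categories. {\em J. Amer. Math. Soc.} {\bf 29} (2016), 857--881.

\bibitem[Bu]{Bu} S. Burciu. An Ito-Michler type theorem and the prime class graph of weakly integral braided fusion categories. {\em arXiv:2611.04942}.

\bibitem[Ch]{Ch} W. Chen. Nonabelian level structures, Nielsen equivalence, and Markoff triples. {\em Ann. of Math.} {\bf 199} (2024), 301--443.

\bibitem[CG]{CG} A. Coste and T. Gannon. Remarks on Galois symmetry in rational conformal field theories. {\em Phys. Lett. B} {\bf 323} (1994), 316--321.

\bibitem[DP]{DP} C. De Concini and C. Procesi. Wonderful models of subspace arrangements. {\em Selecta Math.} {\bf 1} (1995), 459--494.

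\bibitem[De]{De} P. Deligne. \'Equations diff\'erentielles \`a points singuliers r\'eguliers. {\em Lecture Notes in Mathematics} {\bf 163} (1970).

\bibitem[DLN]{DLN} C. Dong, X. Lin and S.-H. Ng. Congruence property in conformal field theory. {\em Algebra Number Theory} {\bf 9} (2015), 2121--2166.

\bibitem[D]{D} J. Dong. Classification of certain weakly integral fusion categories. Preprint (2023).

\bibitem[DGNO]{DGNO} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik. On braided fusion categories I. {\em Selecta Math.} {\bf 16} (2010), 1--119.

\bibitem[EV]{EV} H. Esnault and E. Viehweg. Logarithmic de Rham complexes and vanishing theorems. {\em Invent. Math.} {\bf 86} (1986), 161--194.

\bibitem[EG1]{EG1} P. Etingof and S. Gelaki. Some properties of finite-dimensional semisimple Hopf algebras. {\em Math. Res. Lett.} {\bf 5} (1998), 191--197.

\bibitem[EG2]{EG2} P. Etingof and S. Gelaki. Exact sequences of tensor categories with respect to a module category. {\em Adv. Math.} {\bf 308} (2017), 1187--1208.

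\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik. Tensor categories. {\em Mathematical Surveys and Monographs} {\bf 205}, AMS (2015).

\bibitem[EGO]{EGO} P. Etingof, S. Gelaki and V. Ostrik. Classification of fusion categories of dimension $pq$. {\em Int. Math. Res. Not.} (2004), no. 57, 3041--3056.

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych and V. Ostrik. Weakly group-theoretical and solvable fusion categories. {\em Adv. Math.} {\bf 226} (2011), 176--205.

\bibitem[GHR]{GHR} C. Galindo, S.-M. Hong and E. Rowell. Generalized and quasi-localizations of braid group representations. {\em arXiv:1105.5048}.

\bibitem[GN]{GN} S. Gelaki and D. Nikshych. Nilpotent fusion categories. {\em Adv. Math.} {\bf 217} (2008), 1053--1071.

\bibitem[H]{H} M. Herzog. On finite simple groups of order divisible by three primes only. {\em J. Algebra} {\bf 10} (1968), 383--388.

\bibitem[KSZ]{KSZ} Y. Kashina, Y. Sommerh\"auser and Y. Zhu. On higher Frobenius-Schur indicators. {\em Mem. Amer. Math. Soc.} {\bf 181} (2006), no. 855.

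\bibitem[L]{L} M. Leitz. Elementary proof of Brauer's and Nesbitt's theorem on zeros of characters of finite groups. {\em Proc. Amer. Math. Soc.} {\bf 128} (2000), 3149--3152.

\bibitem[MOPPZ]{MOPPZ} A. Marian, D. Oprea, R. Pandharipande, A. Pixton and D. Zvonkine. The Chern character of the Verlinde bundle over $\overline{\mathcal M}_{g,n}$. {\em J. Reine Angew. Math.} {\bf 732} (2017), 147--163.

\bibitem[Na1]{Na1} S. Natale. On weakly group-theoretical non-degenerate braided fusion categories. {\em J. Noncommut. Geom.} {\bf 8} (2014), 1043--1060.

\bibitem[Na2]{Na2} S. Natale. On the notion of exact sequence: from Hopf algebras to tensor categories. {\em arXiv:2003.12420}.

\bibitem[Nav]{Nav} G. Navarro. Characters and blocks of finite groups. {\em London Mathematical Society Lecture Note Series} {\bf 250} (1998).

\bibitem[NS]{NS} S.-H. Ng and P. Schauenburg. Congruence subgroups and generalized Frobenius-Schur indicators. {\em Comm. Math. Phys.} {\bf 300} (2010), 1--46.

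\bibitem[V]{V} C. Vafa. Toward classification of conformal theories. {\em Phys. Lett. B} {\bf 206} (1988), 421--426.

\end{thebibliography}
\end{document}
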